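# Local uniformization on smooth fourfolds and in transcendence defect one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be algebraically closed of characteristic $p>0$. We prove embedded local uniformization on smooth fourfolds over $k$ for all valuations outside one explicit class of rational rank two. This includes every valuation of rational rank one, with no hypothesis on defect. In arbitrary dimension, and on arbitrary singular varieties, we prove embedded local uniformization for all valuations of transcendence defect at most one. No extension of the function field is made.

## 1. Introduction

A *function field* is a finitely generated extension $K/k$, and $\dim K$ is its transcendence degree. Valuations are trivial on $k$, and *real* means of rank one. For a valuation $v$ with ring $O_v$, value group $\Gamma_v$ and residue field $\kappa_v$, put
$$\operatorname{codim}v=\dim K-\operatorname{trdeg}_k\kappa_v,\qquad D(v)=\operatorname{codim}v-\dim_{\mathbb Q}(\Gamma_v\otimes\mathbb Q).$$
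The number $D(v)\ge0$ is the *transcendence defect*. Valuations with $D(v)=0$ are called *Abhyankar*. A *model* of $v$ is the localization, at the centre of $v$, of a finitely generated $k$-subalgebra of $O_v$ with fraction field $K$.

**Definition.** The valuation $v$ is *monomializable* if every finite set $F\subset O_v\setminus\{0\}$ consists of units times monomials in one regular system of parameters of some regular model.

This is embedded local uniformization. It implies that, along $v$, every variety with function field $K$ can be desingularized, every ideal can be principalized, and every hypersurface can be made a normal crossings divisor.

### Previous results

The two main known cases are the following, and we use both.

* **(CP)** If $\operatorname{codim}v\le3$, then $v$ is monomializable. This follows from Cossart and Piltant's resolution of excellent threefolds [CP], together with embedded resolution of divisors in regular threefolds [CJS].
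* **(KK)** If $D(v)=0$, then $v$ is monomializable (Knaf and Kuhlmann [KK1]).

Local uniformization is also known for separable extensions of an Abhyankar function field lying in its completion [KK2], and under hypotheses that exclude defect [CM, SS]. In general it is known after a finite extension of $K$ [KK2], which can be taken purely inseparable by Temkin's theorem [T1].

Cutkosky and Mourtada [CM, §1] single out embedded local uniformization in ambient dimension four as the unknown statement that blocks the passage beyond threefolds. See also [T2, §2.1]. The preprints [H, Ti] announce general resolution results; we do not use them.

### New results

**Theorem A.** Let $\dim K=4$, and let $v$ be a valuation with a centre on some smooth variety with function field $K$. Then $v$ is monomializable, except possibly when $v$ is real and $\Gamma_v\cong\mathbb Z\oplus\Gamma'$ with $\Gamma'$ a non-cyclic subgroup of $\mathbb Q$.

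Thus all valuations of rational rank one, and all those with finitely generated value group, are covered. By (CP), the smoothness hypothesis is automatic when $K$ is rational or ruled.

**Theorem B.** In every dimension, every valuation with $D(v)\le1$ is monomializable.

Both theorems rest on an induction step. Call a subfield $E\subset K$ *full* if $\Gamma_K/\Gamma_E$ is torsion and $\kappa_K/\kappa_E$ is algebraic.

**Theorem C.** Let $v$ be a real valuation of a function field $K$ of dimension $n$. Assume:

**(H)** Every real valuation $w$ of a function field with $D(w)<D(v)$ and $\operatorname{codim}w<\operatorname{codim}v$ is monomializable.

Then $v$ is monomializable in each of the following cases.

* **(a)** $K$ is finite and unramified over $K'(y)$, where $K'$ is a full subfield of dimension $n-1$.
* **(b)** The completion satisfies $[\widehat K:\widehat K^p]<p^n$.
* **(c)** $K$ has unbounded degree (see §6) over a full subfield $E$ of dimension $n-1$. This holds in particular if $\Gamma_K/\Gamma_E$ or $\kappa_K/\kappa_E$ is infinite.

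Hypothesis (H) holds if $n\le4$, by (CP). It also holds if $D(v)\le2$, by Theorem B. So (b) and (c) also uniformize large classes of valuations on arbitrary singular fourfolds.

We do not settle the exceptional class in Theorem A, nor local uniformization on all singular fourfolds. We also do not claim that our models arise from blow-ups in regular centres.

### Method

The Samuel slope of Benito, Bravo and Encinas [BBE], like Hironaka's polyhedron, is computed by optimizing a coordinate $y$ under translations. Along a valuation with transcendence defect, an optimal translation need not exist. We turn this to our advantage.

Since there is no optimum, we can translate $y$ by a generic amount slightly larger than the limiting distance, while keeping any finitely many given functions unchanged to leading order. The translated valuation has smaller codimension. We uniformize it and then specialize the translation.

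Two further arguments extend this to singular varieties. A Riemann–Roch count gives case (c). An analysis of supports of power series finishes Theorem B. Induction on the transcendence defect goes back to [KK2, T1].

## 2. Preliminaries

Real valuations are written as absolute values, except in §7. For a real-valued $K$ we work inside the completed algebraic closure $\Omega$ of $\widehat K$. For a subfield $N\subset\Omega$, we write $\widehat N$ for its closure, $N^h$ for its henselization, and $\overline N$ for its algebraic closure.

A finite extension $K/K_0$ is *unramified* if $O_K$ is a localization of an étale $O_{K_0}$-algebra. We use these standard facts.

* The value groups are then equal, and $O_K$ is a localization of $O_{K_0}[\zeta]$ for a *Hensel root* $\zeta$. This means that the minimal polynomial $Q$ of $\zeta$ lies in $O_{K_0}[Z]$ and $Q'(\zeta)$ is a unit.
* Being unramified depends only on the henselizations. For separable extensions of real-valued fields it depends only on the completions.
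* If $v$ has a regular model with étale coordinates $w$, then $K/k(w)$ is unramified.

Write $[M:M^p]=p^{\operatorname{pdeg}M}$. The number $\operatorname{pdeg}$ is unchanged by finite extensions. Finite-dimensional subspaces over a complete field are closed, so
$$\operatorname{pdeg}\widehat K\le\operatorname{pdeg}\widehat{K'}+\operatorname{trdeg}(K/K').$$
In particular $\operatorname{pdeg}\widehat K\le\dim K$. Call $K$ *degenerate* if this inequality is strict, as in (b). If $K'$ is discretely valued, then $\widehat{K'}$ is a Laurent series field, and so
$$\operatorname{pdeg}\widehat K\le\operatorname{trdeg}_k\kappa_{K'}+1+\operatorname{trdeg}(K/K').\tag{1}$$

**Lemma 2.1.** If $K/K_0$ is unramified and $v|_{K_0}$ is monomializable, then so is $v$.

*Proof.* Write each $f\in F$ as $f_0\,g(\zeta)/h(\zeta)$, where $f_0\in O_{K_0}$, $g,h\in O_{K_0}[Z]$, and $g(\zeta),h(\zeta)$ are units. Choose a regular model $R_0$ that monomializes the $f_0$ and contains the coefficients of $Q$ and of all $g,h$. The localization of $R_0[\zeta]$ at the centre is essentially étale over $R_0$, and it monomializes $F$. ∎

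The next lemma is a form of the rank reduction of [NS, T2].

**Lemma 2.2.** Let $v$ be composed of $v_1$ and a valuation $v_2$ of $\kappa_{v_1}$. Suppose that $v_1$ is monomializable, and that $v_2$ is monomializable on every finitely generated subfield. Then $v$ is monomializable.

*Proof.* It suffices to turn finitely many given elements into units times *Laurent* monomials. Indeed, do this for $f\in O_v\setminus\{0,1\}$ and for $1-f$, and write $f=uM/N$ with coprime monomials $M,N$. If $N\ne1$, then $M\neq1$. So $N-uM=N(1-f)$ is divisible by a parameter, which contradicts unique factorization modulo that parameter.

Take a regular model $R_1$ of $v_1$, with parameters $z=(z_1,\dots,z_h)$, in which the given elements are units times Laurent monomials. Write $R_1=A_{\mathfrak p}$, where $A$ is a model of $v$ containing $z$. This is possible because any generator of $R_1$ outside $O_v$ can be replaced by its inverse. By lifting generators of a regular model of $v_2$ on the residue field of $R_1$, we may assume that $A/\mathfrak p$ is regular.

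Choose $s\in A\setminus\mathfrak p$ with $s\mathfrak p\subset(z)$. Replace $A$ by the localization of $A[z/s]$ at the centre, and $z$ by $z/s$. Now $\mathfrak p=(z)$ and $A/\mathfrak p$ is unchanged, so $A$ is regular. It remains to monomialize $z$ together with finitely many $a\in A\setminus\mathfrak p$.

Lift étale coordinates of $A/\mathfrak p$ to a tuple $t$ in $A$. Then $(t,z)$ are étale coordinates of $A$, and $v|_{k(t)}$ is a restriction of $v_2$. For a regular model $S$ of $k(t)$ containing $t$, let $A_S$ be the localization of $S\otimes_{k[t]}A$ at the centre. It is essentially étale over $S[z]$.

As in Lemma 2.1, for suitable $S$ each $a$ is congruent modulo $(z)$ to a unit times a monomial $a_0$ of $S$. Let $m$ be the product of the $a_0$. The localization of $A_S[z/m]$ at the centre is regular. Its parameters are those of $S$ together with $z/m$, and in it each $a$ is a unit times $a_0$. ∎

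## 3. Translation

**Proposition 3.1.** Let $K=K'(y)$ be real-valued, with $K'$ full and $y$ transcendental over $K'$. Put $\rho=\inf_{\alpha\in\overline{K'}}|y-\alpha|$. Assume (H), and assume that $\rho=0$ or that $|K'^\times|$ is dense in $\mathbb R_{>0}$. Then $v$ is monomializable.

*Proof.* Since $K'$ is full, $\overline{K'}(y)$ has the same value group and residue field as $\overline{K'}$. Every approximation to $y$ can therefore be improved, and the infimum $\rho$ is not attained.

Write the elements of $F$ as quotients of polynomials from a finite set $G\subset K'[y]\setminus\{0\}$. Choose $c\in K'$ such that
$$\rho<|c|<|y-\beta|\quad\text{for every root }\beta\text{ of every }g\in G.$$
Give $K(t)$ the Gauss norm with $|t|=1$, and define a valuation $\eta$ of $K$ by
$$|f(y)|_\eta=|f(y+ct)|.$$
Its value group lies between those of $K'$ and $K$. Choose $\alpha\in\overline{K'}$ with $|y-\alpha|<|c|$. After extending $\eta$ to $K'(\alpha)(y)$, the element $(y-\alpha)/c$ has transcendental residue $t$. Hence $D(\eta)<D(v)$ and $\operatorname{codim}\eta<\operatorname{codim}v$. By (H), $\eta$ is monomializable.

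For $g\in G$ write
$$\frac{g(y+ct)}{g(y)}=\prod_\beta\Bigl(1+\frac{ct}{y-\beta}\Bigr)=1+\sum_{i\ge1}g_it^i,\qquad g_i\in K.\tag{2}$$
Since $|y+ct-\beta|=|y-\beta|>|c|$, we have $|g|_\eta=|g|$ and $|g_i|_\eta<1$.

Take a regular model of $\eta$, with parameters $z_1,\dots,z_d$, that monomializes $F$ and the nonzero $g_i$. Spread it out to a smooth finitely generated algebra $A\subset O_\eta$ such that:

* $A/(z)$ is smooth of codimension $d$;
* every $f\in F$ is a unit of $A$ times a monomial in $z$;
* every $g_i$ lies in $(z)A$.

For $\lambda\in k$, let $\tau_\lambda$ be the $K'$-automorphism $y\mapsto y+c\lambda$ of $K$. For each $a\in K$, we have $|\tau_\lambda a|=|a|_\eta$ for all but finitely many $\lambda$. So we can choose $\tau=\tau_\lambda$ with $\tau(A)\subset O_v$ and $|\tau z_j|<1$ for all $j$.

Let $R$ be the localization of $\tau(A)$ at the centre of $v$. It is a regular model, and the $\tau z_j$ are part of a regular system of parameters. Put $t=-\lambda$ in (2) and apply $\tau$. This gives
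$$g=\tau(g)\Bigl(1+\sum_{i\ge1}\tau(g_i)(-\lambda)^i\Bigr).$$
The last factor is a unit of $R$. So each $f\in F$ is a unit times $\tau(f)$, which is a unit times a monomial in the $\tau z_j$. ∎

## 4. Proof of Theorem C(a) and (b)

**Lemma 4.1.** If the rational function field $k(x_1,\dots,x_n)$ is degenerate, then after renumbering, $x_n$ has distance zero from $\overline{K'}$, where $K'=k(x_1,\dots,x_{n-1})$. In particular $K'$ is full.

*Proof.* Suppose that each $x_i$ has distance $\rho_i>0$ from the algebraic closure of the field generated by the others. Factoring polynomials in $x_i$ gives $|\partial f/\partial x_i|\le|f|/\rho_i$ for all $f\in k(x)$. So the partial derivatives extend to the completion. The $x_i$ are then $p$-independent there, a contradiction. ∎

**Lemma 4.2.** Let $K$ be real-valued of dimension $n$. Suppose that $K^h$ is finite and unramified over $k(w)^h$ for some $w\in(K^h)^n$. Then $K$ is finite and unramified over $k(w')$ for some $w'\in K^n$.

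*Proof.* The field $K_1=K(w)$ is unramified over both $k(w)$ and $K$. Write $K_1=k(w)(\zeta)=K(\xi)$ with Hensel roots $\zeta$ and $\xi$. Let $Q$ be the minimal polynomial of $\xi$. Choose $\xi_0\in K$ with $|\xi-\xi_0|<1$, and $G_i\in K[Z]$ with $w_i=G_i(\xi)$.

Let $S\subset K_1$ be a finite set containing $w$, $\zeta$, $\xi_0$, $\xi-\xi_0$ and $1/Q'(\xi_0)$. We also include the coefficients of $Q$, of the $G_i$, and of the minimal polynomial of $\zeta$. Express the elements of $S$ as polynomials in $\zeta$ over $k(w)$.

Each $a\in K_1$ has a convergent Taylor series $a(s)\in\widehat K[[s_1,\dots,s_n]]$, with $w(s)=w+s$. Let $\|\cdot\|$ be the Gauss norm on the polydisc $|s|\le\rho$. Choose $\rho$ so small that $\|a(s)-a\|<|a|$ for all nonzero $a\in S$, and for all nonzero numerators and denominators in $k[w]$ occurring in the expressions just chosen.

The iteration $\xi_{j+1}=\xi_j-Q(\xi_j)/Q'(\xi_0)$ converges to $\xi$ in the norm $\|\cdot\|$. For large $j$, put $w_i'=G_i(\xi_j)\in K\cap k[S]$. Then $e=w'-w$ satisfies $\|e\|<\rho$.

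The coefficients of the minimal polynomial of $\zeta$ keep their residues when evaluated at $w'=w+e(0)$. So the residue of $\zeta$ lies in the residue field of a finite unramified extension $N\subset\widehat K$ of $\widehat{k(w')}$. If $|s|\le\rho$ and $w+s\in N^n$, then $\zeta(s)\in N$ by Hensel's lemma, and hence $e(s)\in N^n$.

The map $s\mapsto e(0)-e(s)$ is a contraction of the polydisc with fixed point $0$. It preserves the condition $w+s\in N^n$, because $w+e(0)-e(s)=w'-e(s)$. Iterating from $s=e(0)$ gives $w\in N^n$. Then $\zeta\in N$, so $N=\widehat K$.

Finally, the Jacobian matrix $\partial w'/\partial w$ is congruent to the identity. So $K_1/k(w')$ is finite and separable, and $K/k(w')$ is unramified. ∎

**Proof of (b).** Take a separating transcendence basis of $K$. By Lemma 4.1, $K=K'(y)(z)$, where $y$ has distance zero from $\overline{K'}$ and $z$ is separable over $K'(y)$. Let $P(y,Z)$ be the minimal polynomial of $z$. The implicit function theorem gives a convergent series $z(s)\in\widehat K[[s]]$ with $z(0)=z$ and $P(y+s,z(s))=0$.

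Choose $c\in K'^\times$ so small that $z(ct)$ lies in the Tate algebra $\widehat K\langle t\rangle$, and $\|z(ct)-z\|$ is less than the distance from $z$ to its other conjugates. Pull back the Gauss norm along the $K'$-embedding $y\mapsto y+ct$, $z\mapsto z(ct)$. This defines a valuation $\eta$ of $K$. As in Proposition 3.1, (H) applies to $\eta$. So there is a smooth finitely generated $A\subset O_\eta$ with fraction field $K$.

For all but finitely many $\lambda\in k$, the $K'$-embedding
$$\tau:K\to\widehat K,\qquad y\mapsto y+c\lambda,\quad z\mapsto z(c\lambda)$$
maps $A$ into the valuation ring. Then $\tau(K)$, with the valuation induced from $\widehat K$, has a regular model. It is therefore unramified over some $k(w)$.

We have $\tau(K)\subset K^h$, because $z(c\lambda)$ is separable algebraic over $K'(y)$. Krasner's lemma gives $z\in\tau(K)^h$. Hence $K^h=\tau(K)^h$. By Lemma 4.2, $K$ is unramified over some $k(w')$, which is again degenerate. Now apply Lemma 4.1, Proposition 3.1 and Lemma 2.1. ∎

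**Proof of (a).** If $|K'^\times|$ is dense, use Proposition 3.1 and Lemma 2.1. Otherwise $K'$ is discretely valued. By (1), either $K$ is degenerate or $\operatorname{codim}v\le2$. Apply (b) or (CP), respectively. ∎

## 5. Moving a $p$-basis

This section is a quantitative version of Cohen's construction of coefficient fields.

Let $M\supset k$ be a complete real-valued field with $\operatorname{pdeg}M=n$. For a $p$-basis $w$, let $c(w)\ge1$ be the least constant such that
$$\max_I|a_I^pw^I|\le c(w)\Bigl|\sum_Ia_I^pw^I\Bigr|\qquad(a_I\in M,\ I\in\{0,\dots,p-1\}^n).$$
It is finite because $M^p$ is complete. Iterating the inequality gives, for $q$ a power of $p$ and $a=\sum_{I\in\{0,\dots,q-1\}^n}a_I^qw^I$,
$$\max_I|a_I^qw^I|\le c(w)^{(q-1)/(p-1)}|a|\le c(w)^q|a|.\tag{3}$$

**Lemma 5.1.**

1. There are $p$-bases with $c(w)$ arbitrarily close to $1$. If $e\ne0$ has distance $|e|$ from $M^p$, we may take $w_1=e$.
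2. Let $B$ be a commutative Banach $M$-algebra. Let $w'\in B^n$ satisfy $\|w_i'-w_i\|\le\theta|w_i|$, where $\theta_1=\theta\,c(w)^p<1$. Then there is a $k$-algebra map $\sigma:M\to B$ with $\sigma(w)=w'$ and $\|\sigma(a)-a\|\le\theta_1|a|$. If $B=M$, then $\sigma$ is an isometric automorphism.

*Proof.* (1) Let $M^p\subset N\subsetneq M$ be a field and let $u\in M\setminus N$. After subtracting an element of $N$, we may assume $|u|\le(1+\varepsilon)\operatorname{dist}(u,N)$.

Let $\beta$ have degree less than $p$ over $N$. Since $u$ is purely inseparable over $N$, all conjugates of $\beta$ have the same distance from $u$. Their mean lies in $N$, so $|u-\beta|\ge\operatorname{dist}(u,N)$. Thus $\max(|u|,|\beta|)\le(1+\varepsilon)|u-\beta|$. Factoring $g=\sum_{i<p}g_iZ^i\in N[Z]$ now gives
$$\max_i|g_iu^i|\le(1+\varepsilon)^{p-1}|g(u)|.$$
Choose $w_1,\dots,w_n$ successively in this way. Then $c(w)\le(1+\varepsilon)^{n(p-1)}$.

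(2) Let $\partial^{[J]}$ be the Hasse derivatives attached to $w$. For $J\ne0$, choose a power $q$ of $p$ with $\max J_i<q\le p|J|$. Then $\partial^{[J]}$ is $M^q$-linear, and (3) gives $|w^J\partial^{[J]}a|\le c(w)^{p|J|}|a|$. So the Taylor series
$$\sigma(a)=\sum_J\partial^{[J]}(a)\,(w'-w)^J$$
converges and has the stated properties. If $B=M$, then $\sigma$ is bijective because $\sigma-\mathrm{id}$ is an additive contraction. ∎

**Corollary 5.2.**

1. Let $f\in M\setminus M^p$. If $f'$ is close enough to $f$, then $M(f^{1/p})$ and $M(f'^{1/p})$ are isometric over $k$. If $\operatorname{dist}(f,M^p)=|f|$, it suffices that $|f'-f|<|f|$.
2. A finite extension of the completion of a function field is the completion of a function field of the same dimension.
3. Let $K$ be non-degenerate of dimension $n$. Suppose that $\widehat K$ is finite and unramified over $\widehat{k(w)}$, where $w\in\widehat K^n$ and $k(w_1,\dots,w_{n-1})$ is full. Then $K$ satisfies condition (a) of Theorem C.

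*Proof.* (1) Extend $f$ to a $p$-basis, using Lemma 5.1(1) for the second assertion. Then move $f$ to $f'$ by an automorphism.

(2) Split the extension into separable steps and purely inseparable steps of degree $p$. Use Krasner's lemma for the former and (1) for the latter.

(3) We have $\widehat K=\widehat K^p(w)$, so $w$ is a $p$-basis of $\widehat K$. Move it by an automorphism to a nearby $w'\in K^n$, which then has the same properties. It is $p$-independent in $K$, hence a separating transcendence basis. So $K/k(w')$ is unramified. ∎

## 6. Unbounded degree: proof of Theorem C(c)

Let $E\subset K$ be full with $\operatorname{trdeg}(K/E)=1$. Say that $K$ has *bounded degree* over $E$ if there is an integer $d$ with the following property. For every finite $F\subset K^\times$, there are an extension $L\subset\Omega$ of $\widehat E$ of degree at most $d$ and an $E$-algebra map $\psi:E[F]\to L$ such that
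$$|\psi(f)-f|<|f|\qquad(f\in F).$$
This forces $[\Gamma_K:\Gamma_E]\le d$ and $[\kappa_K:\kappa_E]\le d$.

**Theorem 6.1.** Suppose that $K$ has unbounded degree over $E$. Then there are a finite extension $L/\widehat E$, an isometric $k$-embedding $\sigma:L\to\widehat K$, and $T\in\widehat K$, such that $\sigma(L)$ is full and $\sigma(L)(T)$ is dense.

The embedding $\sigma$ need not be $\widehat E$-linear. Hypothesis (H) is not used.

*Proof.* The compositum $\mathcal K=\widehat EK$ is not finite over $\widehat E$, since otherwise $\psi=\mathrm{id}$ would give bounded degree. So $\mathcal K$ is the function field of a regular projective curve $X$ over $\widehat E$. Degrees and dimensions are taken over $\widehat E$. By Riemann–Roch there is $g\ge0$ with $h^0(\Delta)\ge\deg\Delta+1-g$ for all divisors $\Delta$. Fix a closed point $P$, of degree $\delta$.

Let $C\subset\Omega$ be the completed algebraic closure of $\widehat E$, and let $Y$ be the normalization of $(X_C)_{\rm red}$. The inclusion $\mathcal K\subset\Omega$ defines a point $x$ of the Berkovich curve $Y^{\rm an}$, lying over the generic point of $X$. Since $E$ is full, $x$ has type 1 or 4. By the semistable reduction theorem, such a point has a basis of neighbourhoods that are open discs [BPR].

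Say that a closed point of $X$ *meets* such a disc $\mathbb D$ if some $C$-point above it lies in $\mathbb D$. Let $U\subset\mathcal K^\times$ be the group of functions with no zero or pole meeting $\mathbb D$. Suppose $\mathbb D=\{|z|<1\}$, with centre $a$. The Gauss norms $\|\cdot\|_r$, for $r<1$, then satisfy
$$\|u-u(a)\|_r\le r|u(a)|\qquad(u\in U).\tag{4}$$

Choose a finite set $F$ for which the definition of bounded degree fails with $d=2(g+\delta)$. Shrink $\mathbb D$ so that $F\subset U$ and $P$ does not meet $\mathbb D$. By (4), every closed point meeting $\mathbb D$ has degree greater than $2(g+\delta)$. Such points exist, since algebraic points are dense. Let $\alpha$ be one of minimal degree $d$. Centre $\mathbb D$ at a point $a$ above $\alpha$, and let $L\subset C$ be the residue field of $\alpha$.

*Step 1: evaluation $U\to L^\times$ is surjective.* Choose $m$ with $d-\delta\le m\delta<d$, and put $V=H^0(X,mP)$. The zero divisor of a nonzero element of $V$ has degree less than $d$, so the element lies in $U$. Thus $V$ embeds in $L$, and
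$$\dim V\ge d-\delta+1-g>d/2.$$
For each $\ell\in L^\times$, the subspaces $V$ and $\ell V$ of $L$ therefore meet nontrivially. So $\ell$ is the value of a quotient of two elements of $V$.

For each $\ell\in L$, fix $\tilde\ell\in U\cup\{0\}$ with value $\ell$.

*Step 2: a parameter.* Choose $m'$ with $d+g\le m'\delta<d+g+\delta$, and a nonzero $T\in H^0(X,m'P-\alpha)$. The effective divisor $\operatorname{div}T+m'P-\alpha$ has degree less than $g+\delta<d$. So $T$ has a simple zero at $\alpha$, and no other zero or pole meeting $\mathbb D$.

*Step 3: the coefficient field.* Choose $0<\theta<1$ with $|z(x)|\le\theta$. Let $B$ be the algebra of the closed disc $|z|\le\theta$ over $C$. Let $\mathcal B\subset\mathcal K$ be the ring of functions with no pole meeting $\mathbb D$, and let $\mathcal A$ be its closure in $B$.

Choose a $p$-basis $w$ of $L$ with $\theta\,c(w)^{p+1}<1$. By (4) and Lemma 5.1, there is $\sigma:L\to B$ with $\sigma(w)=\tilde w$ and $\|\sigma(\ell)-\ell\|_\theta\le\theta_1|\ell|$, where $\theta_1=\theta\,c(w)^p$. If $\ell=\sum a_I^qw^I$, then (3) gives
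$$\Bigl\|\sigma(\ell)-\sum_I\tilde a_I^{\,q}\tilde w^I\Bigr\|_\theta=\Bigl\|\sum_I(\sigma(a_I)-\tilde a_I)^q\tilde w^I\Bigr\|_\theta\le(\theta_1c(w))^q|\ell|.$$
Letting $q\to\infty$ shows that $\sigma(L)\subset\mathcal A$.

*Step 4: density.* For $f=f_0\in\mathcal B$, Steps 1 and 2 let us write successively
$$f_i=u_i+Tf_{i+1},\qquad u_i\in U\cup\{0\},\quad f_{i+1}\in\mathcal B.$$
For each $r<1$ we have $\|u_i\|_r=|f_i(a)|\le\|f_i\|_r$. Hence $\|u_iT^i\|_r$ and $\|T^if_i\|_r$ are at most $\|f\|_r$. Taking $r>\theta$ gives $\|T^if_i\|_\theta\le(\theta/r)^i\|f\|_r\to0$. So for large $N$,
$$\Bigl\|f-\sum_{i<N}\sigma(u_i(a))T^i\Bigr\|_\theta\le\theta_1\|f\|_\theta.$$
The same approximation is then available for every $f\in\mathcal A$. Iterating it shows that $\sigma(L)[T]$ is dense in $\mathcal A$.

Finally, evaluate at $x$. This gives a continuous map $\mathcal A\to\widehat K$ whose image contains $\mathcal B$, and $\operatorname{Frac}\mathcal B=\mathcal K$. The resulting embedding of $L$ satisfies $|\sigma(\ell)-\ell|<|\ell|$ for $\ell\ne0$. It is therefore isometric, with full image. ∎

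**Proof of (c).** By (b), we may assume that $K$ is non-degenerate. By Corollary 5.2(2), $L$ is the completion of a function field $L_0$ of dimension $n-1$. Its codimension and transcendence defect are each one less than those of $v$. By (H), $L_0$ is unramified over some $k(u_1,\dots,u_{n-1})$. Then $\widehat K$ is finite and unramified over the closure of $k(\sigma u,T)$, and $k(\sigma u)$ is full. Apply Corollary 5.2(3) and (a). ∎

## 7. Transcendence defect one

In this section $v$ is additive. Call a complete real-valued field $M$ *standard* if it is the closure of a subfield $\kappa(x_1,\dots,x_r,y)$, where:

* $\kappa$ is a function field mapping isomorphically onto the residue field of $M$;
* the $v(x_i)$ form a $\mathbb Z$-basis of the value group $\Gamma$;
* $\operatorname{pdeg}M=\dim\kappa+r+1$.

**Proposition 7.1.** A purely inseparable extension of degree $p$ of a standard field is standard.

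The proof uses normal forms modulo $p$-th powers, in the spirit of Kuhlmann [Ku]. The additional ingredient is the support argument in Step 3.

*Proof.* Let $E=\widehat{\kappa(x)}$. It consists of the series $\sum_{\gamma\in\Gamma}c_\gamma x^\gamma$, with $c_\gamma\in\kappa$, that have finitely many terms below each bound. We call the $c_\gamma x^\gamma$ monomials. Let $M'/M$ be the given extension.

Suppose first that $M'/M$ is not immediate. Then $M'=M(h^{1/p})$, where the leading monomial $e$ of $h$ either has value outside $p\Gamma$ or lies in $\kappa\setminus\kappa^p$. By Corollary 5.2(1), $M'\cong M(e^{1/p})$. In the first case, after a change of basis of $\Gamma$, this field is $M((cx_1)^{1/p})$ for some $c\in\kappa^\times$. In the second case it is obtained by enlarging $\kappa$. Both fields are standard.

Now suppose that $M'/M$ is immediate. By Corollary 5.2(1), and after clearing denominators, we may assume $M'=M(f(y)^{1/p})$ with $f\in E[Y]$.

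*Step 1: approximating $y$.* The condition on $\operatorname{pdeg}M$ gives $y\notin E$. Put $a_0=0$ and $a_{j+1}=a_j+\delta_j$, where $\delta_j$ is the leading monomial of $y-a_j$. The values $\gamma_j=v(\delta_j)$ increase strictly to a finite limit $s$. Put $\varepsilon_j=s-\gamma_j$.

No $a\in E$ satisfies $v(y-a)\ge s$, since it would have infinitely many terms below $s$.

Nor does any $\beta\in\overline E$ satisfy $v(y-\beta)\ge s$. To see this, we may assume by density that $\beta$ is algebraic over $\kappa(x)$. By the generalized stability theorem [Ku], finite extensions of $\kappa(x)^h$ are defectless. They therefore have orthogonal bases containing $1$. So $\beta$ has a best approximation $a\in\kappa(x)^h\subset E$. Comparing $a$ with the $a_j$ would give $v(y-a)\ge s$.

Factoring a nonzero $g\in E[Y]$ now shows that its Hasse derivatives satisfy
$$v(g^{[i]}(y))+is>v(g(y))\qquad(i\ge1).\tag{5}$$
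Say that a sequence $(u_j)$ *stabilizes* at a nonzero monomial $e$ if, for some $\mu>0$, we have $v(u_j-e)\ge v(e)+\mu$ for all large $j$. By (5), the sequence $g(a_j)$ stabilizes at the leading monomial of $g(y)$.

*Step 2: removing $p$-th powers.* Choose a $\kappa^p$-linear projection of $\kappa$ with kernel $\kappa^p$. Apply it to the coefficients $c_\gamma$ with $\gamma\in p\Gamma$, and leave the other coefficients unchanged. This defines an $E^p$-linear projection $\pi$ of $E$, acting term by term, with kernel $E^p$.

Put $b(f)=v(f'(y))+s\in\mathbb R\cup\{\infty\}$. We show by induction on the degree that every $f\in E[Y]$ has one of the following properties:

* **(S)** the sequence $\pi f(a_j)$ stabilizes;
* **(V)** $v(\pi f(a_j))\ge b(f)-\varepsilon_j$ for all large $j$.

Consider the positive multiples $i$ of $p$ for which $\pi f^{[i]}(a_j)$ stabilizes, say at $e_i$. For these $i$, put $b_i=v(e_i)+is$. Let $b$ be the minimum of $b(f)$ and the $b_i$, and let $I=\{i:b_i=b\}$. If $b=b(f)<\infty$, let $e_1$ be the leading monomial of $f'(y)$. Otherwise put $e_1=0$.

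In $f(a_j+Z)$, apply $\pi$ to the coefficient of $Z^i$ whenever $p\mid i$. This subtracts a $p$-th power of a polynomial. We claim that for large $j$ the result is
$$h_j(Z)=\pi f(a_j)+e_1Z+\sum_{i\in I}e_iZ^i+r_j(Z),\tag{6}$$
where each term $uZ^i$ of $r_j$ satisfies $v(u)+i\gamma_j\ge b$.

For the linear term and the terms with stabilizing coefficients, this follows from the definitions. For $i>1$ prime to $p$, use $if^{[i]}=(f')^{[i-1]}$ and (5). For the remaining $i$, the polynomial $f^{[i]}$ satisfies (V) by induction. Since $(f^{[i]})'=(f')^{[i]}$, we get
$$v(\pi f^{[i]}(a_j))+i\gamma_j\ge v((f')^{[i]}(y))+(i+1)\gamma_j.$$
By (5), this is at least $b(f)$ for large $j$. If $f'=0$, the last two kinds of terms vanish. This proves the claim.

Substitute $Z=\delta_j$ in (6) and apply $\pi$. Modulo elements of value at least $b$,
$$\pi f(a_{j+1})-\pi f(a_j)\equiv\pi(e_1\delta_j)+\sum_{i\in I}e_i\delta_j^i.\tag{7}$$
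Put $m=\max(I\cup\{1\})$. The difference in (7) has value at least $b-m\varepsilon_j$. So one of two alternatives holds:

1. $\pi f(a_j)$ stabilizes at a monomial $e$ with $v(e)<b$;
2. $v(\pi f(a_j))\ge b-m\varepsilon_j$ for all large $j$.

*Step 3: in alternative 2, the set $I$ is empty.* Suppose not, so that $b<\infty$ and $m\in I$. Sum (7) from a fixed large $j_0$ onwards. The monomial $e_i\delta_j^i$ has value $b-i\varepsilon_j$. The term $\pi(e_1\delta_j)$ is zero or a monomial of value $b-\varepsilon_j$.

By alternative 2, every term of value less than $b$ must eventually cancel. The series $\pi f(a_{j_0})$ has only finitely many such terms. So for all large $j$, the monomial $e_m\delta_j^m$ must cancel against other terms of the sum. This requires
$$m\varepsilon_j=i\varepsilon_{j'}\quad\text{for some }i<m\text{ and }j'<j.$$
Hence all the $\varepsilon_j$ lie in finitely many lines $\mathbb Q\varepsilon$, and one line contains infinitely many of them. Their differences lie in $\Gamma\cap\mathbb Q\varepsilon$. This group is cyclic, because $\Gamma$ is finitely generated. But the $\varepsilon_j$ decrease strictly to $0$, a contradiction.

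So in alternative 2 we have $b=b(f)$ and $m=1$, which is (V). This completes the induction.

*Step 4: conclusion.* Return to the $f$ defining $M'$. For large $j$ put $h=h_j(y-a_j)$, so that $M'=M(h^{1/p})$.

In alternative 1, the leading monomial of $h$ is $e$. It lies in the image of $\pi$, so it is not a $p$-th power. This contradicts the assumption that $M'/M$ is immediate.

Thus alternative 2 holds, and $b<\infty$ because $h\ne0$. Put $W=(y-a_j)/\delta_j$. By (6),
$$\frac{h-\pi f(a_j)}{e_1\delta_j}=W+R(W),$$
where $R\in E[Z]$ has coefficients of positive value. By successive approximation, $W\in\widehat{E(h)}$. Hence $M'=\widehat{E(h^{1/p})}$, which is standard. ∎

We need one more published result, Temkin's inseparable uniformization of terminal points [T1, §3.2].

**(T)** On a smooth curve over a complete real-valued field of characteristic $p$, every point of type 1 or 4 acquires, after a finite purely inseparable extension of the base, a neighbourhood that is a disc over a further finite extension.

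**Proof of Theorem B.** Suppose $v$ is composed of $v_1$ and $v_2$. By Abhyankar's inequality, $v_1$ and the restrictions of $v_2$ to finitely generated subfields have transcendence defect at most $D(v)$. By Lemma 2.2, induction on the dimension and (KK), we may therefore assume that $v$ is real with $D(v)=1$. Then (H) holds by (KK).

Choose a full Abhyankar subfield $E$ of dimension $n-1$. By Theorem C(b) and (c), we may assume that $K$ is non-degenerate and that $\Gamma_v$ and $\kappa_v$ are finitely generated.

Then $\widehat EK$ is the function field of a curve over $\widehat E$. The curve can be taken smooth after a finite purely inseparable extension of $\widehat E$. By (T), some finite purely inseparable extension $M$ of $\widehat K$ has a dense subfield $N(T)$, with $N/\widehat E$ finite. Here $T$ is transcendental over $N$, because $\operatorname{pdeg}M=n$.

By Corollary 5.2(2), $N=\widehat{N_0}$ for a function field $N_0$ of dimension $n-1$. Theorem C(a) shows that $N_0(T)$ is monomializable. Choose a regular model of it with residue field $\kappa_M$, whose parameters $x_1,\dots,x_{r+1}$ have values generating $\Gamma_M\cong\mathbb Z^r$.

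Lift a separating transcendence basis of $\kappa_M$ to a tuple $t$ in this model. By Hensel's lemma, $k(t)$ extends to a coefficient field $\kappa\subset M$. Since $(t,x)$ are étale coordinates, $M=\widehat{\kappa(x)}$. A monomial change of variables makes $v(x_1),\dots,v(x_r)$ a basis of $\Gamma_M$. So $M$ is standard.

For a suitable power $q$ of $p$, we have $M^q\subset\widehat K\subset M$. The field $M^q$ is standard, and $\widehat K/M^q$ is a finite tower of purely inseparable extensions of degree $p$. By Proposition 7.1, $\widehat K$ is standard.

A standard field is finite and unramified over the closure of $k(t,x_1,\dots,x_r,y)$, where $t$ is a separating transcendence basis of its coefficient field. The subfield $k(t,x_1,\dots,x_r)$ is full. Corollary 5.2(3) and Theorem C(a) finish the proof. ∎

## 8. Proof of Theorem A

By (CP), we may assume that $\kappa_v=k$. If $v$ has rank greater than one, write it as a composite of nontrivial valuations $v_1$ and $v_2$. Then $1\le\operatorname{trdeg}_k\kappa_{v_1}\le3$, so (CP) and Lemma 2.2 apply.

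Now let $v$ be real. Hypothesis (H) holds by (CP). If the rational rank is at least three, apply Theorem B.

Otherwise, let $x_1,\dots,x_4$ be a regular system of parameters at the centre of $v$ on the given smooth variety. Put $K'=k(x_1,x_2,x_3)$. Then $K/K'(x_4)$ is unramified. If $K'$ is full, Theorem C(a) applies. This is always so in rational rank one, because $v$ is nontrivial on $K'$.

In the remaining case, $\Gamma_v$ has rational rank two and $\Gamma_{K'}$ has rational rank one. Equality then holds in Abhyankar's inequality for $K/K'$, so $\Gamma_v/\Gamma_{K'}$ is finitely generated. Hence
$$\Gamma_v\cong\mathbb Z\oplus\Gamma',\qquad\Gamma'=\Gamma_v\cap\mathbb Q\,\Gamma_{K'}.$$
If $\Gamma'$ is cyclic, then $K'$ is discretely valued. By (1), $\operatorname{pdeg}\widehat K\le2$, and Theorem C(b) applies. The only case left is the stated exception. ∎
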